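# SHARP REGULARITY OF ARNOLD TONGUES AT THE CRITICAL LINE

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the family $x\mapsto x+\theta-\frac{K}{2\pi}\sin 2\pi x$, the parameters with a given irrational rotation number form a curve ending on the critical line $K=1$. Computations of de la Llave and Luque indicate that this curve is only finitely differentiable at its endpoint. We prove this for almost every rotation number. The exact threshold of differentiability is a constant, given by the ratio of two scaling exponents of critical circle maps. We also exhibit Diophantine numbers whose curves are $C^\infty$ up to the endpoint. The main tool is a quasiconformal deformation that splits the cubic critical point inside the complexified family.

## Introduction

The basic model for the breakdown of quasiperiodic motion is the Arnold family
$$f_{\theta,K}(x)=x+\theta-\frac{K}{2\pi}\sin 2\pi x .$$
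These maps induce circle diffeomorphisms for $0\le K<1$, and homeomorphisms with one cubic critical point for $K=1$. We write $\varepsilon=1-K$. Given an irrational $\rho\in(0,1)$ and $\varepsilon\in[0,1]$, exactly one value $\theta=\theta_\rho(\varepsilon)$ gives rotation number $\rho$ (see [H1]). The graph of the Lipschitz function $\theta_\rho$ is the *Arnold tongue* of $\rho$.

If $\rho$ is Diophantine, then $\theta_\rho$ is real-analytic on $(0,1]$. This follows from the linearization theorems of Arnold [A], Herman [H1] and Yoccoz [Y1]; see also Risler [R]. At $\varepsilon=0$ smooth linearization is lost. De la Llave and Luque [LL] computed derivatives of Diophantine tongues near this point and concluded that only finitely many stay bounded. Their explanation is that renormalization expands two directions at different rates. One direction changes the rotation number and the other unfolds the critical point.

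Both rates can be read off on the critical line. Let $p_n/q_n$ be the convergents of $\rho=[a_0,a_1,\dots]$. Let $w_n$ be the length of the interval of $\theta$ on which $f_{\theta,1}$ has rotation number $p_n/q_n$. Let $c_n=|f^{q_n}(0)-p_n|$, where $f=f_{\theta_\rho(0),1}$. The $n$-th return map is sensitive to changes of size $w_n$ in $\theta$ and of size $c_n^2$ in $\varepsilon$. We therefore put
$$s(\rho)=\liminf_{n\to\infty}\frac{\log w_n}{2\log c_n}.$$
For the golden mean, Shenker's numerical constants [Sh] give $s(\rho)\approx2.05$. We paraphrase the conclusions of [LL] as follows.

**Conjecture.** *A Diophantine tongue is only finitely differentiable at the critical line, and its threshold of differentiability is $s(\rho)$.*

The closest rigorous work is that of Goncharuk and Yampolsky [GY]. They constructed a renormalization operator with these two unstable directions, and derived lower bounds for the smoothness of closed tongues from its Lyapunov exponents. As far as we know, no upper bound has been proved for any irrational tongue. Hyperbolicity alone gives none, because the coefficient of the predicted singular term could vanish.

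Our main result proves the Conjecture almost everywhere. For non-integer $s$, $C^s$ denotes the usual Hölder class.

**Theorem A.** *There is a constant $s_*$, with $3/2\le s_*<\infty$, such that for Lebesgue almost every $\rho$ we have $s(\rho)=s_*$, and $\theta_\rho$ is of class $C^s$ on $[0,1]$ for every $s<s_*$ and for no $s>s_*$.*

Each half holds more generally. Call $\rho$ *moderate* if $a_n=O(n^b)$ for some $b$. Moderate numbers are Diophantine and have full measure.

**Theorem B.** *If $\rho$ is moderate, then $\theta_\rho$ is of class $C^s$ on $[0,1]$ for every $s<s(\rho)$.*

**Theorem C.** *Let $\nu$ be Lebesgue measure, or the measure for which the digits $a_n$ are independent and uniformly distributed in $\{1,\dots,B\}$, where $B\ge2$. For $\nu$-almost every $\rho$ and every $s>s(\rho)$, there is no polynomial $P$ with $\theta_\rho(\varepsilon)-P(\varepsilon)=O(\varepsilon^s)$ as $\varepsilon\to0$.*

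Theorem B is a bound of the kind found in [GY], obtained by a different method. We shall see that $s(\rho)=\infty$ exactly when $\frac1n\log q_n\to\infty$. Hence the Conjecture cannot hold for all Diophantine numbers.

**Corollary.** *The tongue of the Diophantine number $e-2=[1,2,1,1,4,1,1,6,\dots]$ is of class $C^\infty$ on $[0,1]$.*

Theorem C does not decide individual rotation numbers. In particular, the upper bound for the golden mean remains open.

Our approach comes from de Faria's work on scaling ratios [dF]. There, real return maps are extended to commuting holomorphic maps. Conformal structures are pulled back by the dynamics with no growth of dilatation, and the topological completeness of the complexified Arnold family keeps the deformed maps in the family. In [dF] this serves to compare critical maps. We use it to leave the critical line.

Here is an outline. Sections I and II contain a-priori bounds that are uniform in $K$. In section III we split the critical point by surgery. This gives holomorphic curves that follow the tongue to within $O(w_n)$, for $\varepsilon$ almost as large as $c_n^2$. In section IV we show that, along these curves, a slightly deeper commuting pair is close to a pair of translations. Theorem B follows in section V. In section VI we show that if too many tongues were too smooth, their regular dependence on $\rho$ for $K<1$ could be extrapolated to $K=1$, where it is false. Section VII completes the proof of Theorem A.

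## I. Real bounds near the critical line

In sections I and II we assume $\frac12\le K\le1$, and constants are absolute. We write $X\lesssim Y$ for $X\le CY$, and $X\asymp Y$ for $X\lesssim Y\lesssim X$. The letter $c$ without subscript denotes small positive constants. The distance from $x$ to $\mathbb Z$ is $\|x\|$, and $D(x,r)$ is a complex disk. The arguments of this section are those of Świątek [Sw] and Herman [H3], arranged to be uniform in $K$.

We use the conventions $p_{-1}=q_0=1$, $q_{-1}=p_0=0$ and $q_{k+1}=a_kq_k+q_{k-1}$. Let $\Delta_n$ be the closed interval with endpoints $p_n/q_n$ and $(p_n+p_{n-1})/(q_n+q_{n-1})$. Its irrational points are the numbers whose expansion begins with $a_0,\dots,a_{n-1}$. Its length lies between $\frac12q_n^{-2}$ and $q_n^{-2}$.

*Definition 1.* The map $f=f_{\theta,K}$ *has depth* $n$ if its rotation number $\rho(f)$ lies in $\Delta_n$. We put $F_k=f^{q_k}-p_k$. The interval with endpoints $x$ and $F_k(x)$ is $I_k(x)$, its length is $\ell_k(x)$, and $c_k(f)=\ell_k(0)$. The interval with endpoints $F_k^{-1}(0)$ and $F_k(0)$ is $U_k$.

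Let $f$ have depth $n$, and put $\beta_k=|q_k\rho(f)-p_k|$. For $0\le k<n$ we have
$$\tfrac12q_{k+1}^{-1}\le\beta_k\le q_{k+1}^{-1},\qquad \beta_{k+1}\le\beta_k,\qquad \beta_{k-1}=a_k\beta_k+\beta_{k+1}.$$
Recall that $f^q(x)-p-x$ has the sign of $q\rho(f)-p$ whenever this number is not zero. This has two consequences for $k<n$ and any orbit $x_j=f^j(x)$, $0\le j<q_{k+1}$.

First, *the intervals $I_k(x_j)$ have bounded overlap on the circle.* Indeed, if the $i$-th meets the $j$-th, then $\|(i-j)p_{k+1}/q_{k+1}\|\le2/q_{k+1}$.

Second, *the intervals from $x_j$ to $F_k^3(x_j)$ cover the circle.* Indeed, the interior of each contains another point of the orbit segment modulo 1, namely $F_k(x_j)$ or $F_kF_{k+1}^{-1}(x_j)$.

Since $f'(x)=\varepsilon+2K\sin^2\pi x$, every interval $J$ satisfies
$$|f(J)|/|J|\asymp\varepsilon+\max_{x\in J}\|x\|^2.\tag{1}$$
For three consecutive intervals put
$$\mathrm{Cr}=\frac{|J_1\cup J_2|\,|J_2\cup J_3|}{|J_1|\,|J_3|}.$$

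**Lemma I.1.** *If the intervals $f^j(J_1\cup J_2\cup J_3)$, $0\le j<T$, cover each point of the circle at most $m$ times, then $f^T$ multiplies $\mathrm{Cr}$ by at least $C^{-m}$.*

*Proof.* By (1), a single step multiplies $\mathrm{Cr}$ by at least a positive constant. We use this for the at most $2m$ intervals that contain an endpoint of the arc $\{\cos2\pi x\ge K\}$. The Schwarzian derivative is
$$Sf=4\pi^2K\,\big(\cos2\pi x-K-\tfrac K2\sin^22\pi x\big)/(f')^2 .$$
It is negative outside the arc, so there $f$ increases $\mathrm{Cr}$. On an interval inside the arc, $\log \mathrm{Cr}$ drops by at most twice the variation of $\log f'$. The variation of $\log f'$ on the whole arc is at most $2\log2$. $\square$

**Lemma I.2.** *There is $\lambda\in(0,1)$ such that, if $f$ has depth $n$ and $-1\le l\le k<n$, then:*

(a) *$\ell_k(y)\asymp\ell_k(x)$ for $y$ between $F_k^{-1}(x)$ and $F_k(x)$;*

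(b) *$\ell_k(x)\lesssim\lambda^{k-l}\ell_l(x)$;*

(c) *$c_{k-1}(f)^2\lesssim\varepsilon+c_k(f)^2$ if $k\ge0$;*

(d) *$\ell_k(x)\lesssim\|x\|+c_k(f)$.*

*Proof.* (a) Call $x$ balanced if $\ell_k(x)\lesssim\ell_k(F_k^{\pm1}x)$ for both signs. This says that $\mathrm{Cr}$ is bounded for $I_k(x)$ and its two neighbours. By Lemma I.1, $x$ is balanced as soon as $f^i(x)$ is balanced for some $0\le i\le5q_{k+1}$, with a bounded loss in the constant.

Let $x_*$ minimize $\ell_k$. It is balanced, hence so is $F_k^{-j}(x_*)$ for $j\le5$. It follows that $\ell_k\asymp\min\ell_k$ between $F_k^{-4}(x_*)$ and $F_k^{-1}(x_*)$, so all points of this interval are balanced. Every orbit enters the interval modulo 1 within $q_{k+1}$ steps. Thus all points are balanced, which gives (a).

(b) Since $\beta_{k+1}<2\beta_k$, part (a) gives $\ell_{k+1}\lesssim\ell_k$. Since $2\beta_{k+4}<\beta_k$, the interval $I_k(x)$ contains $I_{k+4}(x)$ and its image under $F_{k+4}$. So $(1+c)\ell_{k+4}\le\ell_k$.

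(c) We may assume $c_k(f)$ is much smaller than $c_{k-1}(f)$. Take the three intervals bounded by the points $0$, $F_k^{-1}(0)$, $F_{k-1}(0)$, $F_{k-1}^2(0)$. By (a), $\mathrm{Cr}\asymp c_{k-1}(f)/c_k(f)$, both for these intervals and for their images under $F_k$. By (1), the first application of $f$ multiplies $\mathrm{Cr}$ by at least $c\,c_{k-1}(f)^2/(\varepsilon+c_k(f)^2)$. By Lemma I.1, the other $q_k-1$ steps multiply it by at least a constant.

(d) If $|x|\le\frac12$, then either $x\in U_k$ or one of the points $F_k^{\pm1}(x)$ lies between $0$ and $x$. Now use (a). $\square$

In particular, on the critical line $c_k\asymp c_{k-1}$ and $C^{-k}\lesssim c_k\lesssim\lambda^k$.

## II. Complex extensions and parameter scalings

The first two lemmas are variants of distortion estimates of Yoccoz [Y1], [Y3] and of de Faria and de Melo [dFM1]. Let $f$ have depth $n$ and let $0\le k\le n$. Put
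$$\omega(x)=\sqrt\varepsilon+\|x\|,\qquad E_k(x)=\min\{1,\ \ell_{k-1}(x)/\omega(x)\}.$$

**Lemma II.1.** *For every $x$, the sum $\sum_{j<q_k}E_k(f^jx)^2$ is bounded. If $\varepsilon>0$, it is $\lesssim\lambda^{k-l}(1+c_l(f)^2/\varepsilon)$ for each $l<k$.*

*Proof.* Reduce the orbit modulo 1 to $[-\frac12,\frac12]$. Assign to each of its points $y$ the largest $i\le k-1$ with $y\in U_i$.

Consider the points with a given $i<k-1$. By Lemma I.2, they satisfy $\omega(y)\gtrsim\sqrt\varepsilon+c_i(f)$ and $\ell_{k-1}(y)\lesssim\lambda^{k-i}c_i(f)$. By bounded overlap, their lengths $\ell_{k-1}(y)$ add up to $O(c_i(f))$. So they contribute
$$\lesssim\lambda^{k-i}\,\frac{c_i(f)^2}{\varepsilon+c_i(f)^2}.$$
The same bound holds for $i=k-1$, since there are boundedly many such points. Sum over $i$, using Lemma I.2(b) for $i>l$. $\square$

**Lemma II.2.** *Write $x_j=f^j(x)$ and $d_j=\ell_{k-1}(x_j)$, and suppose $\sum_{j<T}E_k(x_j)^2\lesssim1$. Then:*

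(a) *$|Df^T|\lesssim d_T/d_0$ on $D(x,cd_0)$.*

(b) *If $d_j\lesssim\omega(x_j)$ for all $j<T$, then $Df^T(x)\asymp d_T/d_0$.*

(c) *Let $\tilde f$ be any map with $|\tilde f-f|\le\sigma_jd_{j+1}$ on $D(x_j,cd_j)$ for $j<T$. If $\sum\sigma_j$ is small enough, then $|\tilde f^T-f^T|\lesssim d_T\sum\sigma_j$ on a smaller disk $D(x,c'd_0)$.*

*Proof.* By (1), statements (a) and (b) hold for a single step. Only boundedly many steps have $E_k(x_j)$ above a fixed small constant. So it suffices to prove (a) and (b) for a block of steps in which $d_j/\omega(x_j)$ is small.

We have $f'\asymp\omega^2$ and $|f''|\lesssim\omega$ on the real line, and $f'''$ is bounded near it. Hence, for complex $h$ with $|h|\le c\,\omega(x)$,
$$\frac{f'(x)}{f(x+h)-f(x)}=\frac1h-\frac{f''(x)}{2f'(x)}+O\Big(\frac{|h|}{\omega(x)^2}\Big).$$
Put $D_j=Df^j(x)$, $h_j=f^j(x+h)-x_j$ and $u_j=D_j/h_j$. As long as $|h_j|\lesssim d_j$, the increment $u_{j+1}-u_j$ equals a term independent of $h$, plus $O(E_k(x_j)^2D_j/d_j)$.

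Let $u_j^\pm$ correspond to $x+h=F_{k-1}^{\pm1}(x)$. These two numbers have opposite signs and size $\asymp D_j/d_j$. Their difference is therefore multiplied at each step by $1+O(E_k(x_j)^2)$. This gives $D_j/d_j\asymp1/d_0$, which is (b).

Now let $|h|\le cd_0$. Comparing $u_j$ with $u_j^+$, we get $|u_j-1/h|\lesssim1/d_0$ by induction on $j$. So $|h_j|\le2D_j|h|\le d_j$, and the induction continues. Cauchy's estimate gives (a).

For (c), let $z_i=\tilde f^i(z)$ and write
$$z_j-f^j(z)=\sum_{i<j}\big(f^{j-i-1}(\tilde f(z_i))-f^{j-i-1}(f(z_i))\big).$$
By (a) and induction on $j$, the sum is $O(d_j\sum\sigma_i)$, and all the points involved stay in the disks where (a) applies. $\square$

**Lemma II.3.** *For $0\le k<n$ we have $\ell_k(x)\gtrsim a_k^{-2}\ell_{k-1}(x)$.*

*Proof.* Let $d=\ell_{k-1}(x)$ and $\varphi(y)=\ell_k(x+yd)/d$. This function is positive. By Lemmas II.1 and II.2(a), its second derivative is bounded on $[-c,c]$. If $\sigma=\varphi(0)$ is small, it follows that $|\varphi'(0)|\lesssim\sqrt\sigma$, and so $\varphi\lesssim\sigma$ on $[-\sqrt\sigma,\sqrt\sigma]$. But $F_k^{a_k+2}(x)$ lies beyond $F_{k-1}^{-1}(x)$. Hence $(a_k+2)\sigma\gtrsim\sqrt\sigma$. $\square$

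*Definition 2.* For $f$ of depth $n$, put $Z_n(f)=\int_0^1\ell_{n-1}(y)^{-2}\,dy$.

The overlap and covering properties and Lemma I.2(a) give, for every $x$,
$$Z_n(f)\asymp\sum_{j=1}^{q_n}\frac1{\ell_{n-1}(f^jx)}.\tag{2}$$

The next proposition is close to the parameter estimates of [Sw] and [GS2].

**Proposition II.4.** *Let $f$ have depth $n$.*

(a) *If $|t|\ge C/Z_n(f)$, then $|\rho(f+t)-\rho(f)|>q_n^{-2}$.*

(b) *If $f+t$ also has depth $n$, then $|t|\lesssim1/Z_n(f)$, $Z_n(f+t)\asymp Z_n(f)$ and $c_{n-1}(f+t)\asymp c_{n-1}(f)$.*

(c) *If $K=1$, then $w_n\asymp1/Z_n(f)$.*

*Proof.* (a) Say $t>0$, and let $G$ be whichever of $F_{n-1}^{\pm1}$ moves points to the right. Fix $x$ and use the notation of Lemma II.2 with $k=n$. By Lemma II.1 and (2), there is a range $1\le i\le j\le i'\le q_n$ over which $\sum1/d_j\gtrsim Z_n(f)$, and in which $E_n(x_j)$ is small for $j<i'$. By Lemma II.2(b), $Df^{i'-j}\asymp d_{i'}/d_j$ on $[x_j,G^3x_j]$.

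The points
$$z_j=f^{i'-j}\big((f+t)^{j-i+1}(x_{i-1})\big),\qquad i-1\le j\le i',$$
increase with $j$, starting from $x_{i'}$. If $z_{i'}\le G^3x_{i'}$, then $z_j-z_{j-1}\gtrsim t\,d_{i'}/d_j$ for each $j$, and summing gives $tZ_n(f)\lesssim1$.

So for $t\ge C/Z_n(f)$ we have $(f+t)^{i'}(x)\ge z_{i'}>G^3x_{i'}$. By monotonicity, $(f+t)^{q_n}(x)\ge G^3f^{q_n}(x)$. As $x$ was arbitrary, the rotation number has increased by at least $3\beta_{n-1}/q_n>q_n^{-2}$.

(b) The first claim follows from (a). By Lemma II.2(a) and (2), $|\partial_\theta\log\ell_{n-1}(x)|\lesssim Z_n$. Hence $1/Z_n$ is uniformly Lipschitz on the interval of parameters of depth $n$. This interval has length $\lesssim1/Z_n$ when $Z_n$ is evaluated at any of its points. So all values of $Z_n$ on it are comparable, and then so are all values of $c_{n-1}$.

(c) The upper bound follows from (b). For the lower bound, let $g$ be the critical map of the family with $g^{q_n}(0)=p_n$. By Lemma II.2(a) and the cubic critical point,
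$$|g^{q_n}(z)-p_n|\lesssim|z|^3/c_{n-1}(g)^2\qquad\text{for }|z|\le c\,c_{n-1}(g).\tag{3}$$
By Lemma II.2(c), for $|t|\le c/Z_n(g)$ the map $(g+t)^{q_n}-p_n$ sends an interval around $0$ into itself. So it has a fixed point. $\square$

Now apply (2) at $x=0$ on the critical line. The first term of the sum, the Cauchy–Schwarz inequality and Lemma II.3 give, respectively,
$$w_n\lesssim c_n^3,\qquad w_n\lesssim q_n^{-2},\qquad a_n^{-4}w_n\lesssim w_{n+1}.\tag{4}$$
Also $w_{n+1}\lesssim w_n$ by Lemma I.2(b). Since $\log(1/c_n)\asymp n$ for large $n$, we obtain the following.

**Corollary II.5.** *For every irrational $\rho$ we have $s(\rho)\ge3/2$. Moreover $s(\rho)=\infty$ if and only if $\frac1n\log q_n\to\infty$.* $\square$

## III. Splitting the critical point

In sections III to V we fix a moderate $\rho$. Constants may depend on $\rho$, and $N$ is large. By (4), $\log(1/w_N)\lesssim N\log N$. Put
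$$R_N=N^{-5}\min_{k\le N}c_k^2\asymp N^{-5}c_N^2 .$$

**Theorem III.1.** *There are uniformly bounded holomorphic functions $\Theta_N$ on $D(0,2R_N)$, real on the real axis, with the following property. For $0\le\varepsilon\le R_N$, the map $f_*=f_{\theta_\rho(\varepsilon),1-\varepsilon}$ satisfies*
$$|\theta_\rho(\varepsilon)-\Theta_N(\varepsilon)|\lesssim w_N,\qquad Z_N(f_*)\asymp1/w_N,\qquad c_{N-1}(f_*)\asymp c_N .$$

We first record a fact about holomorphic motions.

**Lemma III.2.** *Let $H_\tau$ be uniformly quasiconformal homeomorphisms of $\mathbb C$ commuting with $z\mapsto z+1$. Suppose they depend holomorphically on $\tau$ in a disk of fixed radius about $\tau_0$, and that $H_{\tau_0}=\mathrm{id}$. Let $|\tau-\tau_0|\le\sigma\le2N^{-2}$ and $e^{-N^2}\le d\le1/N$. Then $|H_\tau z-H_\tau z'|\asymp d$ when $|z-z'|=d$, and*
$$|H_\tau^{\pm1}z-H_\tau^{\pm1}z'-(z-z')|\lesssim\sigma N^2d\qquad\text{when }|z-z'|\le d .$$

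*Proof.* Such maps form a compact family modulo translations. So for $0<|z-z'|\le1$, the function $\log(C/|H_\tau z-H_\tau z'|)$ is positive and harmonic in $\tau$. Harnack's inequality gives the first claim. It follows that $H_\tau^{\pm1}$ map disks of radius $d$ into disks of radius $O(d)$. The Schwarz lemma on $|\tau-\tau_0|\le2N^{-2}$ now gives the second claim for $H_\tau$, and hence for its inverse. $\square$

*Proof of Theorem III.1.* Let $g=f_{\theta_N,1}$ be the critical map with $g^{q_N}(0)=p_N$. By Proposition II.4, $c_{N-1}(g)\asymp c_N$ and $Z_N(g)\asymp1/w_N$. Near $0$ write $g=\theta_N+\phi^3$, with $\phi$ real and univalent. Put
$$r=c_N/N,\qquad B=\{|\phi|<r\},\qquad B'=\{|\phi|<2r\}.$$

The intervals $I_{N-1}(g^j0)$ are the gaps of the critical cycle, and adjacent gaps are comparable. By Lemmas II.2(a) and I.2(d), the sets $g^j(B')$ with $0<j<q_N$ are disjoint from $B+\mathbb Z$. By (3), $g^{q_N}-p_N$ maps $B'$ into $\{|\phi|<r/2\}$.

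*The surgery.* We use the technique of Douady and Hubbard [DH]. Let $\chi$ be a smooth real function equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac9{10},\infty)$. Define
$$g_\tau=\theta_N+\phi^3+\tau r^2\phi\,\chi(|\phi|/r)\quad\text{on }B.$$
Extend this to $B+\mathbb Z$ by $g_\tau(z+1)=g_\tau(z)+1$, and let $g_\tau=g$ elsewhere.

For $\tau$ in a small disk independent of $N$, the map $g_\tau$ is quasiregular with dilatation at most 2. It is holomorphic off $A+\mathbb Z$, where $A=\{r/2\le|\phi|\le r\}$. Its critical points modulo 1 are the two solutions $z_\pm$ of $\phi^2=-\tau r^2/3$. Moreover $g_\tau(B)\subset g(B')$, so an orbit that has met $B+\mathbb Z$ never meets $A+\mathbb Z$ afterwards.

Let $\mu_\tau$ be the Beltrami coefficient of $g_\tau$ on $A+\mathbb Z$. Pull it back to all points whose orbits reach $A+\mathbb Z$, and set it equal to zero elsewhere. These pull-backs use only the holomorphic map $g$. Hence $\mu_\tau$ is $g_\tau$-invariant, holomorphic in $\tau$, and bounded by $1/3$ *whatever the period $q_N$*.

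The Ahlfors–Bers theorem [AB] gives solutions $h_\tau$ of the Beltrami equation that commute with $z\mapsto z+1$ and depend holomorphically on $\tau$. They are conformal on $\{|\phi|<r/2\}$ and on $g(B')$. After a translation depending holomorphically on $\tau$, we may assume $h_\tau(z_+)+h_\tau(z_-)=0$. Then $h_0=\mathrm{id}$, and $h_\tau$ preserves $\mathbb R$ for real $\tau$.

*The deformed map lies in the family* (compare [dF, Lemma IV.8]). The map $f_\tau=h_\tau g_\tau h_\tau^{-1}$ is entire. Both $h_\tau$ and its inverse are uniformly continuous. So the periodic function $f_\tau(z)-z$ grows at most exponentially in $|\operatorname{Im}z|$, and it is unbounded at both ends of the cylinder. It is therefore a trigonometric polynomial with both positive and negative frequencies.

Since $f_\tau$ has two critical points modulo 1, the degree is one. Since their sum is zero, $f_\tau=f_{\theta(\tau),K(\tau)}$. Here $\theta(\tau)$ is the mean of the two critical values, and $K(\tau)=1/\cos(2\pi h_\tau(z_+))$. Both are holomorphic and bounded.

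*The size of the deformation.* Let $|\tau|\le2N^{-2}$. By Lemma III.2 and Koebe's distortion theorem,
$$2|h_\tau(z_+)|=|h_\tau(z_+)-h_\tau(z_-)|\asymp r|\tau|^{1/2}.$$
In particular $|h_\tau|\lesssim r$ on $B$. Also, $\varepsilon(\tau)=1-K(\tau)$ satisfies $|\varepsilon(\tau)|\asymp r^2|\tau|$. Hence $\varepsilon(\tau)$ is univalent on $D(0,cN^{-2})$, with $|\varepsilon'(\tau)|\asymp r^2$, and its image contains $D(0,2R_N)$. Define $\Theta_N(\varepsilon(\tau))=\theta(\tau)$.

If $0\le\varepsilon\le R_N$, then $\tau$ is real. The map $f_\tau$ has the cycle $h_\tau(g^j0)$, of rotation number $p_N/q_N$, and so has depth $N$. By Lemma III.2, the gaps of this cycle are comparable to those of $g$. Using (2) and $|h_\tau(0)|\lesssim r$, we get $Z_N(f_\tau)\asymp1/w_N$ and $c_{N-1}(f_\tau)\asymp c_N$. Proposition II.4(b), applied to $f_\tau$ and $f_*$, finishes the proof. $\square$

## IV. Commuting pairs beyond the critical scale

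We use Arnold's local linearization theorem [A] in the following standard form. The dependence on $u$ is holomorphic because his iteration converges uniformly on the ball in question.

**Theorem IV.1.** *There is a constant $b_0$ with the following property. Let $0<\gamma<\frac12$, and suppose $|\alpha-p/q|\ge\gamma q^{-3}$ for all $p/q$. Consider the 1-periodic holomorphic functions $u$ on $|\operatorname{Im}z|<1$ with $\sup|u|<\gamma^{b_0}$. On this ball there is a holomorphic function $\Lambda(u)$, with $|\Lambda|\le1$, such that $z+\alpha+u(z)+\Lambda(u)$ is conjugate to $z+\alpha$. The conjugacy is holomorphic on $|\operatorname{Im}z|<\frac12$, commutes with $z\mapsto z+1$, and has derivative within $\frac12$ of $1$. If $u$ is real, so are $\Lambda(u)$ and the conjugacy.*

Fix $\varepsilon_0\in[R_{N+1},R_N]$. Let $f_*=f_{\theta_\rho(\varepsilon_0),1-\varepsilon_0}$ and $t_0=\theta_\rho(\varepsilon_0)-\Theta_N(\varepsilon_0)$. Put
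$$M'=N+\lceil\log^4N\rceil,\qquad M=M'+\lceil\log^2N\rceil,\qquad \sigma=\exp(-\log^6N).$$
For $\zeta=(\zeta_1,\zeta_2)$ in the unit bidisk, consider the parameters
$$\varepsilon=\varepsilon_0(1+\sigma\zeta_2),\qquad \theta=\Theta_N(\varepsilon)+t_0+\sigma w_N\zeta_1.\tag{5}$$
Finally, let
$$\alpha(\rho')=\frac{q_M\rho'-p_M}{q_{M-1}\rho'-p_{M-1}},\qquad \alpha=\alpha(\rho)=-[a_M,a_{M+1},\dots].$$

**Proposition IV.2.** *There is a holomorphic family of maps $\Phi_\zeta(z)=z+\alpha+u_\zeta(z)$, with $u_\zeta$ periodic on $|\operatorname{Im}z|<1$, such that:*

(a) *$\sup|u_\zeta|$ tends to zero faster than any power of $1/N$;*

(b) *for real $\zeta$, the map $\Phi_\zeta$ is real and has rotation number $\alpha(\rho(f_{\theta,1-\varepsilon}))$;*

(c) *at $\zeta=0$ this rotation number has a derivative in $\zeta_1$, of modulus $\gtrsim\sigma$.*

*Proof.* We write $L$ for any quantity bounded by $\exp(C\log^5N)$. We write $\delta$ for any quantity that tends to zero faster than all powers of $1/N$. The symbols $F_k,\ell_k,E_k$ refer to $f_*$. Since $\rho$ is moderate, Lemma II.3 gives
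$$q_M/q_N\le L,\qquad \ell_{N-1}\le L\,\ell_{k}\quad(N\le k\le M).$$

*Step 1: the pair of $f_*$ is close to a pair of translations.* Apply Lemma II.1 with $k=M'$ and $l=N-1$. The sum of $E_{M'}^2$ over $q_M$ consecutive iterates is
$$\lesssim(q_M/q_{M'})\,\lambda^{M'-N}N^5\le\exp(C\log^3N-c\log^4N)\lesssim1 .$$
So Lemma II.2 applies with $k=M'$ and $T\le q_M$.

Let $d=c_{M'-1}(f_*)$, and let $k=M-1$ or $M$. Then $F_k-\mathrm{id}$ is $O(d)$ on $D(0,cd)$. By Lemma I.2(b), it is at most $\delta d$ on the real diameter. The two-constants theorem and Cauchy's estimate give $|F_k'-1|\le\delta$ on $D(0,cd/4)$. Note also that $c_{M-1}(f_*)\le\delta d$.

*Step 2: dependence on the parameters.* In the notation of section III, the map with parameters (5) is $f_\tau+t$, and $f_*=f_{\tau_0}+t_0$. Here $|\tau_0|\lesssim N^{-3}$, $|\tau-\tau_0|\le\sigma$ and $|t-t_0|\le\sigma w_N$. Put
$$H=h_\tau h_{\tau_0}^{-1},\qquad \tilde f=H^{-1}\circ(f_\tau+t)\circ H .$$
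Then $\tilde f(z)=H^{-1}(H(y)+t)$, where $y=h_{\tau_0}g_\tau h_{\tau_0}^{-1}(z)$.

Outside $h_{\tau_0}(B)+\mathbb Z$ we have $y=f_{\tau_0}(z)$. On that set, $|y-f_{\tau_0}(z)|\lesssim\sigma r^3$, by Lemma III.2 and Koebe's theorem for $h_{\tau_0}$ on $g(B')$. Since $|t|\lesssim w_N$, Lemma III.2 gives
$$|\tilde f-f_*|\lesssim\sigma N^2w_N+\sigma r^3\,\mathbf 1_{h_{\tau_0}(B)+\mathbb Z}.$$

We apply Lemma II.2(c) along $x_j=f_*^j(0)$, $j\le q_M$, with $k=M'$. By (2), the first error term contributes at most $\sigma L$ to $\sum\sigma_j$. The second term occurs only when $x_j\in U_{N-1}+\mathbb Z$, by Lemma I.2(d). This happens at most $L$ times, and each time $\ell_{N-1}(x_{j+1})\gtrsim c_N^3$ by (1). So $\sum\sigma_j\le\sigma L$.

For $|\tau-\tau_0|\le N^{-2}$ we have $|H(0)|\lesssim r$. The Schwarz lemma and Lemma III.2 then give $|H^{\pm1}-\mathrm{id}|\lesssim\sigma N^2c_N$ on $D(0,c_N)$. Conjugating back by $H$, we find for $k=M-1,M$ that
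$$|(f_\tau+t)^{q_k}-p_k-F_k|\le\sigma Lc_N\le\delta\,c_{M-1}(f_*)\qquad\text{on }D(0,cd).$$

Rescale the two maps $(f_\tau+t)^{q_k}-p_k$ by the factor $F_{M-1}(0)$. By Step 1, we obtain a commuting pair $(\xi_\zeta,\eta_\zeta)$, holomorphic in $\zeta$. On $D(0,100)$, the map $\xi_\zeta$ is within $\delta$ of $z+1$, and $\eta_\zeta$ is within $\delta$ of $z+\alpha_0$ for a fixed $\alpha_0\in[-1,0]$.

*Step 3: glueing.* This step is a holomorphic form of Lanford's glueing (cf. [dF, §I], [Y3]). Let $\Pi$ be the square $|\operatorname{Re}z|,|\operatorname{Im}z|<4$. Consider the operator $v\mapsto v(\cdot+1)-v$, from bounded holomorphic functions on $\Pi\cup(\Pi+1)$ to those on $\Pi$. It has a bounded right inverse that respects real symmetry. To construct one, solve the difference equation smoothly using a partition of unity. The $\bar\partial$-derivative of this solution is periodic and bounded, and it is removed by the Cauchy transform on the cylinder.

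The contraction principle now gives $\psi=\mathrm{id}+O(\delta)$, holomorphic in $\zeta$, with $\psi(z+1)=\xi_\zeta(\psi(z))$ on $\Pi$. The map $\Phi_\zeta=\psi^{-1}\eta_\zeta\psi$ commutes with $z\mapsto z+1$. So it extends to the strip $|\operatorname{Im}z|<1$, where it is within $\delta$ of $z+\alpha_0$.

For real $\zeta$, the functional equation extends $\psi$ to an increasing embedding of $\mathbb R$. Hence, for all integers $i,j$, the maps $\Phi_\zeta^i+j$ and $\eta_\zeta^i\xi_\zeta^j$ move $0$ in the same direction. This proves (b). Taking $\zeta=0$ gives $|\alpha_0-\alpha|\le\delta$, and (a) follows.

*Step 4: transversality.* By the Herman–Yoccoz theorem [Y1], the Diophantine diffeomorphism $f_*$ has a smooth linearization $h$. The formula for the derivative of the rotation number [H2] gives
$$\frac{\partial\rho}{\partial\theta}=\int_0^1(h'\circ f_*)\,h'\,dx=\int_0^1\frac{(h')^2}{f_*'}\,dx\ge\frac12\int_0^1(h')^2\,dx .$$
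The intervals $I_{N-1}(f_*^j0)$, $1\le j\le q_N$, have disjoint interiors, and their images under $h$ have length $\asymp1/q_N$. By Cauchy–Schwarz and (2), the last integral is $\gtrsim1/(q_N^2w_N)$. Since $|\alpha'(\rho)|\asymp q_M^2$, we get (c). $\square$

The next theorem says that the tongues are regular in both variables, up to subexponential losses.

**Theorem IV.3.** *For each integer $d\ge1$ there is a sequence $L_N=e^{o(N)}$ such that the following holds for all $\varepsilon_0\in[R_{N+1},R_N]$.*

(a) *The function $\theta_\rho$ extends holomorphically to $D(\varepsilon_0,\varepsilon_0/L_N)$, and $|\theta_\rho-\Theta_N|\lesssim w_N$ there.*

(b) *There is a polynomial $Q$ of degree at most $d$ such that*
$$|\theta_{\rho'}(\varepsilon_0)-Q(\rho')|\le L_N\big(q_N^2|\rho'-\rho|\big)^{d+1}$$
*for all irrational $\rho'$ with $q_N^2|\rho'-\rho|\le1/L_N$.*

*Proof.* Since $\rho$ is moderate, $\alpha$ satisfies the hypothesis of Theorem IV.1 with $\gamma$ a fixed negative power of $N$. By Proposition IV.2(a), the function $\Lambda(\zeta)=\Lambda(u_\zeta)$ is defined on the bidisk.

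For real $\zeta$, the rotation number of $\Phi_\zeta$ differs from $\alpha$ by $O(|\Lambda(\zeta)|)$. It equals $\alpha$ only if $\Lambda(\zeta)=0$, by strict monotonicity at irrational values. Thus $\Lambda(0)=0$ and $|\partial_{\zeta_1}\Lambda(0)|\gtrsim\sigma$. By the implicit function theorem, the zero set of $\Lambda$ contains a holomorphic graph over $|\zeta_2|<c\sigma^2$. Its real points lie on the tongue of $\rho$. This proves (a).

For (b), set $\zeta_2=0$ and use the coordinate that linearizes $\Phi_0$. In this coordinate the family is $z+\alpha+O(\zeta_1)$ on a fixed strip. Perform $d$ steps of averaging. Each step solves one cohomological equation on a slightly smaller strip, at the cost of a power of $N$.

For real $\zeta_1$ with $|\zeta_1|\le N^{-C}$, the family is then conjugate to
$$z+\alpha+P(\zeta_1)+O(N^C|\zeta_1|^{d+1}).$$
Here $C$ depends on $d$, and $P$ is a polynomial with $P(0)=0$ and coefficients $O(N^C)$. So the rotation number is $\alpha+P(\zeta_1)+O(N^C|\zeta_1|^{d+1})$.

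By Proposition IV.2(c), $|P'(0)|\gtrsim\sigma$. We can therefore invert this expansion to order $d$, with constants and range controlled by powers of $\sigma$. Finally, $\alpha(\rho')$ is a bounded holomorphic function of $q_M^2(\rho'-\rho)$ on $D(0,\frac14)$, and $q_M/q_N=e^{o(N)}$. Substituting and truncating at degree $d$ gives (b). $\square$

## V. Smoothness up to the critical line

*Proof of Theorem B.* Only a neighbourhood of $\varepsilon=0$ matters. We may assume $k-1<s<k$ for an integer $k$. Choose $s<s'<s(\rho)$, so that $w_j\le R_j^{s'}$ for all large $j$.

The function $v_j=\Theta_{j+1}-\Theta_j$ is bounded on $D(0,2R_{j+1})$. By Theorem III.1, it is $O(w_j)$ on $[0,R_{j+1}]$. Approximate it by its Taylor polynomial of degree $C\log(1/w_j)$, and apply Markov's inequality to this polynomial. We get
$$|v_j^{(k)}|\lesssim w_j\big(\log(1/w_j)\big)^{2k}R_j^{-k}\lesssim R_j^{s-k}\qquad\text{on }[0,R_{j+1}].$$

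Let $\varepsilon\in[R_{N+1},R_N]$. By Theorem IV.3(a) and Cauchy's estimate,
$$|(\theta_\rho-\Theta_N)^{(k)}(\varepsilon)|\lesssim w_N(L_N/\varepsilon)^k\lesssim\varepsilon^{s-k}.$$
Now write $\theta_\rho=\Theta_{N_0}+\sum_{N_0\le j<N}v_j+(\theta_\rho-\Theta_N)$, with $N_0$ fixed. Since $R_N\lesssim\lambda^{2(N-j)}R_j$, summing gives $|\theta_\rho^{(k)}(\varepsilon)|\lesssim\varepsilon^{s-k}$. Hence $\theta_\rho^{(k-1)}$ is Hölder of exponent $s-k+1$ up to $\varepsilon=0$. $\square$

## VI. The loss of smoothness

We first show that, on the critical line, parameter intervals shrink much faster than the corresponding intervals of rotation numbers. This is a quantitative form of the singularity of the invariant measure, due to Khanin [Kh] and to Graczyk and Świątek [GS1]. The constants in the lemma are absolute.

**Lemma VI.1.** *There is $\vartheta<1$ such that, if $n\ge2$ and $a_n,\dots,a_{n+j}\le2$, then*
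$$w_{n+j}\,q_{n+j}^2\lesssim\vartheta^j\,w_n\,q_n^2 .$$

*Proof.* Let $f$ be the critical map with rotation number $\rho$ and $\mu$ its invariant measure. Write $I_k=I_k(0)$. The partition $\mathcal P_k$ of the circle consists of the long atoms $f^i(I_{k-1})$, $1\le i\le q_k$, and the short atoms $f^i(I_k)$, $1\le i\le q_{k-1}$. These partitions are nested. Put
$$V_k=\sum_{J\in\mathcal P_k}\frac{\mu(J)^2}{|J|}.$$

By (2) and Proposition II.4(c), the long atoms contribute $\asymp1/(w_kq_k^2)$. By Lemma II.3 and $\beta_k\le\beta_{k-1}/a_k$, the short atoms contribute at most a constant times as much. So it suffices to find $m$ such that $V_{k+m}\ge(1+c)V_k$ whenever $a_k,\dots,a_{k+m}\le2$.

Let $J'$ range over the atoms of $\mathcal P_{k+m}$ inside an atom $J\in\mathcal P_k$. Then
$$\sum_{J'}\frac{\mu(J')^2}{|J'|}-\frac{\mu(J)^2}{|J|}=\sum_{J'}|J'|\Big(\frac{\mu(J')}{|J'|}-\frac{\mu(J)}{|J|}\Big)^2 .$$
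If $J$ is long, Lemma II.3 bounds $|J'|/|J|$ from below in terms of $m$. So it is enough to show that each long $J$ contains some $J'$ whose density differs from that of $J$ by a factor of at least 2.

Suppose $J$ contains no such $J'$. Then
$$|A|/|J|\asymp\mu(A)/\mu(J)$$
for every interval $A\subset J$ with $\mu(A)\ge4\beta_{k+m-1}$, with constants independent of $m$. The long atoms other than the last avoid the interior of $I_{k-1}\cup I_k$. By Lemmas I.2(d) and II.2(b), the iterates of $f$ between long atoms thus have bounded distortion. So the same comparison holds in $f(I_{k-1})$ and in $F_k(I_{k-1})$.

Take $l\in\{k+m-6,\,k+m-5\}$ with the parity of $k-1$. Apply the comparison to $f(I_l)\subset f(I_{k-1})$ and to $I_l\subset F_k(I_{k-1})$. By (1),
$$(c_l/c_{k-1})^3\asymp\beta_l/\beta_{k-1}\asymp c_l/c_{k-1}.$$
This contradicts Lemma I.2(b) when $m$ is large. $\square$

For $s>0$ and an integer $A\ge1$, let $S(s,A)$ be the set of irrational $\rho'$ for which some polynomial $P$ of degree at most $s$ satisfies
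$$|\theta_{\rho'}(\varepsilon)-P(\varepsilon)|\le A\varepsilon^s\qquad(0\le\varepsilon\le\tfrac12).$$
This set is closed in the irrationals. The next proposition shows that it has holes of definite relative size.

**Proposition VI.2.** *Let $\rho$ be moderate, with $s(\rho)<s$, and let $S=S(s,A)$. There is $m$ such that, for infinitely many $n$, some word $b_1,\dots,b_m$ in $\{1,2\}$ has the following property: no element of $S$ has an expansion beginning with $a_0,\dots,a_{n-1},b_1,\dots,b_m$.*

*Proof.* Choose $s'$ and $\kappa>0$ with $s(\rho)<s'<(1-\kappa)s$. We consider only the infinitely many $n$ for which $w_n\ge c_n^{2s'}$.

*Step 1: extrapolation to the critical line.* Put $k=\lfloor s\rfloor$ and $\varepsilon_i=i\,c_n^{2(1-\kappa)}$ for $1\le i\le k+1$. Lagrange interpolation gives constants $\gamma_i$, depending only on $k$, such that for all $\rho'\in S$,
$$\theta_{\rho'}(0)=\sum_i\gamma_i\,\theta_{\rho'}(\varepsilon_i)+O\big(c_n^{2(1-\kappa)s}\big).$$
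The error term is $o(w_n)$.

Let $N$ be such that $\varepsilon_i\in[R_{N+1},R_N]$. Then $c_N/c_n\gtrsim c_n^{-\kappa}$, which grows exponentially with $n$. Since consecutive $c_j$ are comparable, $n-N\ge\kappa'n$ for some $\kappa'>0$. Hence
$$q_N^2|\rho'-\rho|\le q_N^2/q_n^2\lesssim2^{-\kappa'n}\qquad\text{for all }\rho'\in\Delta_n .$$
We also have $w_n\ge C^{-n}$. So for $d$ large enough, independently of $n$, the error in Theorem IV.3(b) is $o(w_n)$ at every $\varepsilon_i$. We obtain polynomials $Q_n$ of degree at most $d$ with
$$\theta_{\rho'}(0)=Q_n(\rho')+o(w_n)\qquad\text{uniformly for }\rho'\in S\cap\Delta_n.\tag{6}$$

*Step 2: the contradiction.* Choose $m_1\ge1$ with $2^{m_1}\ge d$. Let $j\ge2$ be a large integer, to be fixed below, and put $m=m_1+j+3$. Suppose the conclusion fails for this $m$. Then for all large $n$ under consideration, each $u\in\{1,2\}^{m_1}$ and each $b\in\{1,2\}$, there is $\rho_{u,b}\in S$ whose expansion begins with
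$$a_0,\dots,a_{n-1},\ u,\ \underbrace{1,\dots,1}_{j},\ b,\ 1,\ 1 .$$

The numbers $\rho_{u,1}$ and $\rho_{u,2}$ share their first $n'=n+m_1+j$ digits. Let $q'$ and $w'$ be the corresponding denominator and locking width. The two numbers are at distance $\asymp(q')^{-2}$. By Proposition II.4, their critical parameters differ by $O(w')$. By (6), the mean value theorem and Lemma VI.1, there is a point between them at which
$$|Q_n'|\lesssim(\vartheta^j+o(1))\,w_nq_n^2 .$$
Here $o(1)\to0$ as $n\to\infty$ with $j$ fixed.

As $u$ varies, we get at least $d$ such points. Their mutual distances are $\gtrsim q_n^{-2}$, with a constant depending only on $d$. Since $Q_n'$ has degree less than $d$, the same estimate holds on all of $\Delta_n$, with a constant independent of $j$. So the oscillation of $Q_n$ on $\Delta_n$ is $\lesssim(\vartheta^j+o(1))w_n$.

On the other hand, take a word $u$ beginning with 1 and a word $u'$ beginning with 2. The rational number $[a_0,\dots,a_{n-1},2]$ separates $\rho_{u,1}$ from $\rho_{u',1}$. By (4), its locking interval has length $\gtrsim w_n$. By (6), the oscillation of $Q_n$ is therefore $\gtrsim w_n$. This is a contradiction if $j$ is chosen large. $\square$

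*Proof of Theorem C.* Almost every $\rho$ is moderate. Conditionally on any initial digits, each word in $\{1,2\}^m$ comes next with $\nu$-probability bounded below in terms of $m$ and $\nu$. By the martingale convergence theorem, for $\nu$-almost every $\rho\in S(s,A)$,
$$\nu\big(S(s,A)\cap\Delta_n\big)/\nu(\Delta_n)\to1 .$$
By Proposition VI.2, this cannot happen at a moderate $\rho$ with $s(\rho)<s$. So $\{\rho\in S(s,A):s(\rho)<s\}$ is $\nu$-null. Take the union over rational $s$ and integer $A$. $\square$

## VII. Universality of the threshold

It remains to show that $s(\rho)$ is almost everywhere constant. We use the rigidity theorem that grew out of [dF], through [dFM1], [dFM2], [KY] and [KT]. We need it in the form given in [GMM, Theorem A]: *two $C^4$ circle homeomorphisms with the same irrational rotation number, each with a unique critical point of cubic type, are conjugate by a $C^1$ diffeomorphism matching the critical points.*

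**Lemma VII.1.** *If the continued fractions of $\rho$ and $\tilde\rho$ have a common tail, then $s(\rho)=s(\tilde\rho)$.*

*Proof.* Let $f$ and $\tilde f$ be the corresponding critical maps of the family. Suppose $a_{l+i}=\tilde a_{\tilde l+i}$ for all $i\ge0$, with $l,\tilde l\ge2$. Glue the commuting pairs $(F_l,F_{l-1})$ and $(\tilde F_{\tilde l},\tilde F_{\tilde l-1})$ as in [dF, §I]. With suitable orientations, this gives two $C^\infty$ critical circle maps with the same rotation number.

The rigidity theorem provides a bi-Lipschitz map between fixed neighbourhoods of $0$ that conjugates $F_{l+i}$ to $\tilde F_{\tilde l+i}$ for all large $i$. In particular $c_{l+i}\asymp\tilde c_{\tilde l+i}$.

The map $f$ is minimal [Y2], so every orbit enters a given neighbourhood of $0$ within a bounded time. Also $\ell_{n-1}(fx)\le2\ell_{n-1}(x)$. By (2), it follows that $Z_n(f)\asymp\int_U\ell_{n-1}^{-2}$ for any fixed neighbourhood $U$ of $0$ and all large $n$. The same holds for $\tilde f$. Hence $Z_{l+i}(f)\asymp Z_{\tilde l+i}(\tilde f)$, and $w_{l+i}\asymp\tilde w_{\tilde l+i}$ by Proposition II.4(c). $\square$

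*Proof of Theorem A.* The function $s(\rho)$ is measurable, and by Lemma VII.1 it is invariant under the Gauss map. By ergodicity, it equals a constant $s_*$ almost everywhere. By Lévy's theorem, $\frac1n\log q_n$ has a finite limit almost everywhere. So Corollary II.5 gives $3/2\le s_*<\infty$. Theorem B gives smoothness below $s_*$. A function of class $C^s$ differs from its Taylor polynomial by $O(\varepsilon^s)$, so Theorem C excludes smoothness above $s_*$. $\square$

*Proof of the Corollary.* The digits of $e-2$ satisfy $a_n=O(n)$ and $\frac1n\sum_{k<n}\log a_k\to\infty$. So this number is moderate, and $s(e-2)=\infty$ by Corollary II.5. Apply Theorem B. $\square$
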